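# Breaking the decoupling barrier for the Mizohata–Takeuchi inequality in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Mizohata–Takeuchi inequality on $B_R\subset\mathbb R^2$ with loss $R^{1/3-c}$, for an absolute $c>0$, for every $C^{10}$ curve of nonvanishing curvature. The exponent $1/3$ of Carbery, Iliopoulou and Wang is optimal for $C^2$ curves and for arguments based on the decoupling axioms. The main new tool is an inverse theorem for waves that refocus repeatedly.

## 1. Introduction

Let $\Sigma\subset\mathbb R^2$ be a compact curve with nonvanishing curvature, and let $X$ be the X-ray transform. Let $\mathcal C_\Sigma(R)$ be the best constant in

$$\int_{B_R}|\widehat{g\,d\sigma}|^2w\le \mathcal C_\Sigma(R)\,\|Xw\|_\infty\|g\|_{L^2(\Sigma)}^2,\qquad w\ge0 .$$

The Mizohata–Takeuchi conjecture asserted that $\mathcal C_\Sigma$ is bounded. Cairo [C] disproved it. Cairo, Fenves, Kovač, Oliveira, Zakharov and Zhang [CFKOZZ] then showed that $\mathcal C_\Sigma(R)$ grows at least like a small power of $R$ for every $C^{2,\beta}$ curve. The remaining problem is the rate of growth.

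For $C^2$ curves, Carbery, Iliopoulou and Wang [CIW] proved

$$\mathcal C_\Sigma(R)\le C_{\Sigma,\varepsilon}R^{1/3+\varepsilon}.\tag{1.1}$$

This has remained the best upper bound, even for the circle and the parabola (see [S]). There are two obstacles to improving it.

* Guth showed that the local constancy and orthogonality axioms behind decoupling cannot give a smaller exponent [CIW, §7].
* Cairo and Zhang [CZ] showed that $1/3$ is sharp for a dense family of $C^2$ curves; see also [F].

**Theorem 1.** *There is an absolute constant $c>0$ such that every compact $C^{10}$ curve $\Sigma\subset\mathbb R^2$ with nonvanishing curvature satisfies*
$$\mathcal C_\Sigma(R)\le C_\Sigma R^{1/3-c}\qquad(R\ge1).$$

With [CFKOZZ], this places the exponents of the circle and the parabola strictly between $0$ and $1/3$. Our proof is by contradiction and does not compute $c$. We do not treat higher dimensions.

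**Outline.** In §2 we use the high–low method of Guth, Maldague and Wang [GMW] to show that a near-extremiser of (1.1) must resemble Guth's example: it refocuses on a sparse set once every $R^{2/3}$ units of time. In §§3–7 we show that the focal points of such a wave line up, as in the Talbot effect. This uses the exact phase of the kernel, which the decoupling axioms do not see. In §8 we find a line carrying too much weight.

**Conventions.** We write $e(s)=e^{2\pi is}$. We work along a sequence $R\to\infty$ and pass to subsequences freely. The notations $A\lessapprox B$ and $A=\tilde O(B)$ mean $|A|\le R^{o(1)}B$, uniformly in the objects under discussion, and $\approx$ is the two-sided version. A bound with loss $R^\eta$ for every fixed $\eta>0$ gives such a bound, by letting $\eta\to0$ slowly.

A subset is *dense* if its relative size or measure is $\gtrapprox1$. A quantity is *negligible* if it is $O(R^{-c})$ for some fixed $c>0$. Negligible phase errors do not affect a lower bound $\gtrapprox1$ for an average. Side lengths are rounded to powers of $2$.

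We use the following *uniformisation*. Given $J$ partitions of a set of size $R^{O(1)}$, pigeonhole the dyadic sizes of the $J$ parts containing a point. Then repeatedly delete any part retaining less than a fraction $(2J)^{-1}(C\log R)^{-J}$ of its original points. If $J\to\infty$ slowly, a dense subset remains, and in each partition its nonempty parts have the same size up to $R^{o(1)}$.

## 2. Near-extremisers refocus

Suppose Theorem 1 fails. Then there are curves for which $\limsup\log\mathcal C_\Sigma(R)/\log R$ is arbitrarily close to $1/3$. After cutting them into short arcs and applying affine maps, we may work with

$$Eg(x,t)=\int g(\xi)e(x\xi-t\varphi(\xi))\,d\xi,\qquad \|\varphi-\xi^2/4\|_{C^{10}[-9,9]}\le c_0,$$

where $c_0$ is a small absolute constant. For each curve, choose a nearly extremal scale $R$ so large that the constant in (1.1) is $R^{o(1)}$, with $\varepsilon\to0$. We obtain $g\in L^2[0,1]$ and $w$ with $\|g\|_2=\|Xw\|_\infty=1$ and $\int_{B_R}|Eg|^2w\gtrapprox R^{1/3}$. We may assume $R=\kappa^{2J}$, where $\kappa$ is a power of $2$ and $J\to\infty$ slowly.

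In each unit square $Q$ meeting $B_R$, take a point maximising $|Eg|$, and keep it independently with probability $w(Q)\le1$. Chernoff's inequality and dyadic pigeonholing give a set $U$ and a number $\Lambda$ such that

$$\text{every strip of width 1 contains }\lessapprox1\text{ points of }U,\tag{2.1}$$
$$|Eg|\ge\Lambda\text{ on }U,\qquad \Lambda^2|U|\gtrapprox R^{1/3}.\tag{2.2}$$

Uniformise $U$, so that each occupied dyadic $\rho$-square contains $\approx\mathcal N(\rho)$ points. Let $\mathcal G(\rho)$ be the best constant in $\sum_{U\cap B}|Ef|^2\le\mathcal G(\rho)\|f\|_2^2$, over all $\rho$-squares $B$ and $f\in L^2[-2,2]$. Then

$$\mathcal G(\rho)\lessapprox\max_{1\le r\le\rho}\mathcal N(r)r^{-1/2},\qquad \mathcal G(\rho)\lessapprox\mathcal N(\rho)^{2/5}.\tag{2.3}$$

Indeed, with a smooth frequency cutoff, the kernel $K$ of $EE^*$ is $O((1+|z|)^{-1/2})$, and Schur's test gives the first bound. For the second, let $\chi_r(z)=|B_r\cap(B_r+z)|/|B_r|$. The matrix $(K\chi_r)(p-q)$ is an average of localisations to $r$-balls, so it has norm $\lessapprox r^{1/3}$ by (1.1), (2.1) and Sobolev embedding on unit balls. The remaining matrix has entries $O(r^{-1/2})$. Take $r=\mathcal N(\rho)^{6/5}$.

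For a dyadic interval $\tau\subset[0,1]$, let $\Box_\tau$ be a $C|\tau|\times C|\tau|^2$ rectangle around the corresponding arc. Let $T_\tau$ be the dual $|\tau|^{-1}\times|\tau|^{-2}$ rectangle centred at $0$.

**Proposition 2.** *There is a dyadic $N\approx R^{1/3}$ such that:*

*(a) $\mathcal N(\rho)\lessapprox\rho/N$ for $N\le\rho\le N^2$.*

*(b) For $\gtrapprox N$ dyadic intervals $\theta$ of length $1/N$, there is a dense $U_\theta\subset U$, with $\lessapprox1$ points in each translate of $T_\theta$, such that*
$$|E(g1_\tau)(p)|\gtrsim\Lambda\big(|\tau|+\|g1_\tau\|_2^2\big)\qquad(p\in U_\theta,\ \tau\supset\theta\text{ dyadic}).$$

*Proof.* **Pruning.** Let $\rho_j=\kappa^j$, let $\mathcal I_j$ be the dyadic intervals of length $1/\rho_j$, and put $\omega_\tau=|T_\tau|^{-1}(1+\|\cdot\|_{T_\tau})^{-10}$. Let $u_\tau=\phi_RE(g1_\tau)$, where $\phi_R$ is a Schwartz cutoff to $B_R$ with spectrum in $B_{1/R}$ and $\phi_R\ge1$ on $U$.

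We construct functions $f_\tau$ with spectrum in $\Box_\tau$, starting with $f_\tau=u_\tau$ for $\tau\in\mathcal I_J$. Write

$$G_j=\sum_{\tau\in\mathcal I_j}|f_\tau|^2*\omega_\tau,\qquad S_j=\sum_{p\in U}G_j(p).$$

For $\tau\in\mathcal I_J$, (2.1) gives $\sum_p\omega_\tau(p-z)\lessapprox R^{-1}$ for all $z$. Since $\sum_{\mathcal I_J}\|f_\tau\|_2^2\lesssim R$,

$$\sup_z\sum_{p\in U}G_J(p+z)\lessapprox1.\tag{2.4}$$

At level $j$, take a nonnegative Schwartz partition of unity $\{\psi_T\}$ adapted to translates of $T_\tau$, with spectrum in $\Box_\tau-\Box_\tau$. Put $A_j=C_1JS_j/(\Lambda|U|)$. Let $f_\tau^\flat$ be the sum of those $\psi_Tf_\tau$ with $\|\psi_T^{1/2}f_\tau\|_\infty\le A_j$. Then $|f_\tau^\flat|\le|f_\tau|$ and $|f_\tau^\flat|\lesssim A_j$. By local constancy,

$$|f_\tau-f_\tau^\flat|\le A_j^{-1}\sum_T\psi_T^{1/2}\big\|\psi_T|f_\tau|^2\big\|_\infty\lesssim A_j^{-1}|f_\tau|^2*\omega_\tau .$$

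Set $f_{\tau'}=\sum_{\tau\subset\tau'}f_\tau^\flat$ for $\tau'\in\mathcal I_{j-1}$. At every level, $\sum\|f_\tau\|_2^2\le C^JR$. If $C_1$ is large, then also

$$\sum_{p\in U}\sum_{\tau\in\mathcal I_j}|u_\tau-f_\tau|(p)\le\Lambda|U|/10,\tag{2.5}$$

and the same holds with $f_\tau^\flat$ in place of $f_\tau$.

**High and low frequencies.** Split $G_{j-1}$ smoothly at frequency $1/\rho_j$. The low part is $O(G_j)$ by local orthogonality. Outside $B_{1/\rho_j}$, the sets $\Box_{\tau'}-\Box_{\tau'}$ overlap $O(\kappa)$ times. Hence

$$\|G_{j-1}^{\rm hi}\|_2^2\lesssim\kappa\sum_{\tau'}\|f_{\tau'}\|_4^4\lessapprox A_j^2R .$$

The high part has spectrum in $B_{C/\rho_{j-1}}$, so $\sum_U|G^{\rm hi}_{j-1}|^2\lessapprox\mathcal N(\rho_j)\rho_j^{-2}A_j^2R$. By Cauchy–Schwarz and (2.2),

$$S_{j-1}\le S_j\Big(C+W\big(\mathcal N(\rho_j)R^{2/3}\rho_j^{-2}\big)^{1/2}\Big),$$

where $1\le W=R^{o(1)}$ is independent of $j$. Let $N$ be the largest $\rho_j$ with $\rho_j^2\le W^2\mathcal N(\rho_j)R^{2/3}$. Then $S_j\lessapprox1$ whenever $\rho_j\ge N$.

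**Proof of (a).** Let $\rho=\rho_j\ge N$ and $f=\sum_{\mathcal I_j}f_\tau$. By (2.5), $\sum_U|f|^2\gtrapprox R^{1/3}$. Localise $f$ to a $\rho$-square $B$ and slice its spectrum into translates of the curve. This gives

$$\sum_{U\cap B}|f|^2\lesssim\mathcal G(\rho)\rho^{-1}\|f\phi_B\|_2^2\lesssim\mathcal G(\rho)\,\rho\,G_j(p)\qquad(p\in B).$$

Averaging over $p\in U\cap B$ and summing over $B$ yields

$$R^{1/3}\mathcal N(\rho)\lessapprox\rho\,\mathcal G(\rho).\tag{2.6}$$

For $R^{1/2}\le\rho\le R$, the same argument applies with $G_J$ averaged at scale $\rho$, by (2.4). So (2.6) holds for $N\le\rho\le R$.

At $\rho=N$, (2.3) and the definition of $N$ give

$$R^{1/3}\mathcal N(N)\lessapprox N\mathcal N(N)^{2/5}\lessapprox R^{1/3}\mathcal N(N)^{9/10}.$$

Thus $\mathcal N(N)\approx1$ and $N\approx R^{1/3}$. Now (2.3) and (2.6) give $\mathcal G(\rho)\lessapprox1+\mathcal G(\rho)\rho^{1/2}/N$. Hence $\mathcal G(\rho)\lessapprox1$ for $\rho\le N^{2-\eta}$, for each fixed $\eta>0$. Then (2.6) proves (a).

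**Proof of (b).** Call $\tau$ *bad for $p$* if $|u_\tau(p)|<\frac\Lambda{10}(|\tau|+\|g1_\tau\|_2^2)$. Let $\Theta(p)$ consist of the $\theta$ lying in no bad interval. The maximal bad intervals of length at least $1/N$ contribute at most $\Lambda/5$ to $u_{[0,1]}(p)$. So $\sum_{\theta\in\Theta(p)}|u_\theta(p)|\ge4\Lambda/5$. Using (2.5) and $|f^\flat_\theta|\lessapprox(\Lambda|U|)^{-1}$, we get

$$\sum_{p}|\Theta(p)|\gtrapprox\Lambda^2|U|^2\gtrapprox N|U|.$$

Part (a) gives $\sum_\theta|U\cap(p+2T_\theta)|\lessapprox N$ for each $p$. By Markov's inequality, at least half of the pairs $(p,\theta)$ just counted satisfy $|U\cap(p+2T_\theta)|\lessapprox1$. Pigeonholing in $\theta$ finishes the proof. ∎

## 3. The inverse theorem

Fix $\theta$ as in (b), with left endpoint $\xi_\theta$. A bounded affine change of frequency variables moves this point of the curve to $0$ and arranges $\varphi(\xi)=\xi^2/4+O(\xi^4)$. The new $\varphi$ is within $O(c_0)$ of $\xi^2/4$ in $C^{10}[-7,7]$. Make the dual linear change in $(x,t)$. We call these the *adapted coordinates*.

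Next replace $(x,t,\xi)$ by $(x/N,t/N^2,N\xi)$. Until §8, $E$ is defined with $\varphi_N(\xi)=N^2\varphi(\xi/N)$. By (2.2) and (b), $U_\theta$ becomes a beam in the following sense.

**Definition.** A *beam* is a set $V$ of $N^{O(1)}$ points with $|t|\lessapprox N$ such that:

* **(B1)** Each unit square contains $\lessapprox1$ points of $V$.
* **(B2)** For each $C\le a\le N$, there is a unit vector $g_a\in L^2[-a,a]$ with $|Eg_a|^2\gtrapprox aN/|V|$ on $V$.

Dense subsets of beams are beams. Call a fixed $\nu\in(0,1)$ *admissible* if, for some $c>0$,
$$|\varphi_N(\xi)-\xi^2/4|\le N^{-c}\quad\text{for }|\xi|\le N^{\nu+c}.$$

**Theorem 3.** *Let $V$ be a beam and let $\nu$ be admissible. Then every point of some dense subset of $V$ lies in an axis-parallel $N^\nu\times N^{-2\nu}$ rectangle containing $\gtrapprox N^\nu$ points of $V$.*

### 3.1 Linked cells

Let $\Phi(x,t)$ be the critical value of $x\xi-t\varphi_N(\xi)$. Put $n=N^\nu$. If $\nu$ is admissible, then

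$$\Phi(x,t)=x^2/t+\text{negligible}\qquad(|x|\le n,\ 1\le|t|\lessapprox1).\tag{3.1}$$

A *cell* is a dyadic $n\times1$ rectangle. Consider three cells in one column, with mutual distances at least $1$ and $\lessapprox1$. We call $(C_0;C_1,C_2)$ *linked* if there are $P\subset V\cap C_0$ with $|P|\gtrapprox n$, and coefficients $|c_q|\le1$, such that

$$\Big|\sum_{q\in V\cap C_j}c_qe(\Phi(p-q))\Big|\gtrapprox n\qquad(p\in P,\ j=1,2).\tag{3.2}$$

**Lemma 4.** *For every beam and every $0<\nu\le1$, there are cells $C,C',C_0,C_1,C_2$ such that $(C_0;C_1,C_2)$ and all three triples $(C;C',C_l)$ are linked.*

*Proof.* Pass to a dense subset whose occupied cells each contain $\sim n'$ points, and lie in rows of one parity and columns of one parity. Choose $\epsilon=N^{-o(1)}\to0$ so that all losses in the definition of a beam are at most $1/\epsilon$. Put $M=\lceil\epsilon^{-60}\rceil$ and $a=n/(4M)$.

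Let $\chi$ be a bump function supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. For $p=(x,t)$, put
$$e_p(\xi)=a^{-1/2}\chi(\xi/a)e(-x\xi+t\varphi_N(\xi)).$$
Then $\langle e_q,e_p\rangle=k(p-q)$, where $|k(x,t)|\lesssim(1+a|x|)^{-1/2}$. This improves to $(1+a|x|)^{-2}$ when $|x|\ge4a|t|$. By (B1) and Schur's test,

$$\Big\|\sum_{p\in V\cap C}c_pe_p\Big\|^2\lesssim\epsilon^{-1}\sum|c_p|^2\quad\text{for each cell }C.\tag{3.3}$$

Choose unimodular $c_p$ with $\langle c_pe_p,g_a\rangle>0$, and put $v_C=\sum_{V\cap C}c_pe_p$. By (B2), $\|\sum v_C\|^2\ge\epsilon N|V|$.

Divide the rows into $O(N/(\epsilon M))$ bands of $M$ rows and apply Cauchy–Schwarz. Within bands, the terms joining different columns total $\tilde O(n^{-3}|V|)$. So in some band and column, with $k_0\le M$ occupied cells, the sum $v$ of the $v_C$ satisfies $\|v\|^2\gtrsim\epsilon^2Mk_0n'$. By (3.3), $k_0\gtrsim\epsilon^3M$. It follows that a family $\mathcal J$ of $\gtrsim\epsilon^3M$ of these cells satisfies
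$$\operatorname{Re}\langle v_C,v/\|v\|\rangle\gtrsim\epsilon^{5/2}\sqrt{n'}.$$

Let $\mathcal J'\subset\mathcal J$ be any subfamily with at least $\epsilon^{-25}$ members. Then $\|\sum_{\mathcal J'}v_C\|^2\gtrsim\epsilon^5n'|\mathcal J'|^2$. Thus $|\langle v_C,e_p\rangle|$ has mean $\gtrsim\epsilon^5$, as $C$ ranges over $\mathcal J'$ and $p$ over the points in its cells. Its mean square is $\lesssim\epsilon^{-2}$ by (3.3). So it is $\gtrsim\epsilon^5$ with probability $\gtrsim\epsilon^{12}$.

By Cauchy–Schwarz, a fraction $\gtrsim\epsilon^{24}$ of the triples of distinct cells $(C_0;C_1,C_2)$ in $\mathcal J'$ satisfy

$$|\langle v_{C_1},e_p\rangle|,\ |\langle v_{C_2},e_p\rangle|\gtrsim\epsilon^5\quad\text{for }\gtrsim\epsilon^{24}n'\text{ points }p\in C_0 .\tag{3.4}$$

Apply this first to $\mathcal J$. We find $C,C'$ and a family $\mathcal J'$ of $\gtrsim\epsilon^{24}|\mathcal J|$ cells, each completing $(C;C',\cdot)$ to such a triple. Then apply it to $\mathcal J'$ to find $C_0,C_1,C_2$.

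It remains to see that (3.4) implies linking. For $|t|\ge1$, stationary phase gives
$$k(x,t)=(a^2|t|)^{-1/2}\big(b_\pm(x/(at))\,e(\Phi(x,t))+O(1/a)\big),$$
with $b_\pm$ bounded and Lipschitz. So (3.4) forces $n'\gtrapprox n$. The amplitude has Lipschitz constant $\lessapprox1$ in $(x/n,t)$. After restricting $p$ to one of $\lessapprox1$ subrectangles of $C_0$, we may replace the amplitude by a function of $q$. This gives (3.2). ∎

### 3.2 Reduction to three propositions

Uniformise $V$ and pass to a subsequence. Every occupied dyadic $N^\nu\times N^{-\sigma}$ rectangle then contains $\approx N^{m(\nu,\sigma)}$ points, for a Lipschitz function $m$ on $[0,1]\times[0,2]$. By (B1) and Lemma 4, $m(\nu,0)=\nu$.

Call $(\nu,\sigma)$ *flat* if $m(\nu,\sigma)=\nu$. Since $m(\nu,\sigma)-\nu$ is nonincreasing in both variables, flatness passes to smaller $\nu$ and $\sigma$.

**Proposition A.** *Some $(\nu,\sigma)$ with $\nu,\sigma>0$ is flat.*

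**Proposition B.** *If $(\nu_0,2\nu_0)$ is flat and $\nu\in[\nu_0,1.1\nu_0]$ is admissible, then $(\nu,1.6\nu_0)$ is flat.*

**Proposition C.** *If $\nu$ is admissible and $(\nu,\sigma)$ is flat for some $\sigma>\nu$, then $(\nu,2\nu)$ is flat.*

Proposition A makes $(\nu_0,2\nu_0)$ flat for small $\nu_0>0$. Finitely many applications of B and C then reach any admissible $\nu$. This proves Theorem 3.

### 3.3 Two tools

**Lemma 5.** *Let $(z_i)$ be a finite family in $[-1,1]$ in which the proportion of pairs with $|z_i-z_{i'}|\le1/B$ is $\lessapprox1/B$. Let $|c_i|\le1$ and $\epsilon\gtrapprox1$. Then the set of $(a,b)\in[-B,B]^2$ with $|\mathbb E_i\,c_ie(az_i+bz_i^2)|\ge\epsilon$ is covered by $\lessapprox1$ unit squares.*

*Proof.* Discard a proportion at most $\epsilon/2$ of the indices, so that each interval of length $1/B$ contains a proportion at most $D/B$, with $D\lessapprox1$. Suppose the set contains $k$ points that are $W$-separated. Sum the corresponding exponentials, with suitable unimodular coefficients, to form $F(z)$. Sobolev's inequality and van der Corput's lemma give
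$$k^2\epsilon^2\lesssim D\int_{-1}^1\big(|F|^2+B^{-2}|F'|^2\big)\lesssim D(k+k^2W^{-1/2}).$$
Taking $W=C(D/\epsilon^2)^2$ gives $k\lesssim D/\epsilon^2$. ∎

For a quadruple of points, write $\Delta f=f(p_1)-f(p_2)-f(p_3)+f(p_4)$.

**Lemma 6.** *Let $P\subset V$ be divided into $\lessapprox|P|/b$ groups, each contained in a $b\times1$ rectangle, where $b\ge1$. Suppose $|c_q|\le1$ and*
$$\mathbb E_{p\in P}\prod_{j=1,2}\big|\mathbb E_{q\in Q_j}c_qe(\Phi(p-q))\big|\gtrapprox1.$$
*Then there are $\gtrapprox b|P|^2$ quadruples such that $p_1,p_2$ share a group, $p_3,p_4$ share a group, $\Delta\lfloor x\rfloor=0$, and*
$$\big|\mathbb E_{q\in Q_j}e(\Delta\Phi(\cdot-q))\big|\gtrapprox1\qquad(j=1,2).$$

*Proof.* For suitable unimodular $d_p$,
$$\mathbb E_{q_1,q_2}\Big|\sum_pd_pe(\Phi(p-q_1)+\Phi(p-q_2))\Big|\gtrapprox|P|.$$
Apply Cauchy–Schwarz over the groups, and then over the $O(b)$ values of $\lfloor x_1\rfloor-\lfloor x_2\rfloor$. This gives
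$$|P|^4\lessapprox(|P|/b)^2\,b\sum_{\text{quadruples}}\ \prod_j\big|\mathbb E_{q\in Q_j}e(\Delta\Phi(\cdot-q))\big|.$$
By (B1), the sum has $\lessapprox b|P|^2$ terms. ∎

## 4. Proof of Proposition A

Suppose the proposition fails. Then $F(\sigma)=1-\sigma-m(1-\sigma,\sigma)$ is positive on $(0,1)$, and $F(0)=0$. As in Vinogradov's method, we form long sums of phases. We show that the resulting family of functions is both large and small.

Put $\nu=10^{-4}$, $n=N^\nu$ and $F_*(\sigma)=\min_{[\sigma,1-\nu]}F$. Choose $0<\sigma_1<\nu$ with $F(\sigma_1)=F_*(\sigma_1)$; a minimiser of $F$ on $[\sigma,1-\nu]$ will do, for small $\sigma$. Set
$$\rho=N^{-\sigma_1},\qquad N'=N^{1-F(\sigma_1)},\qquad w_0=n/N.$$

In Steps 1 and 2, all geometry refers to the coordinates $(X,t)=(x/N,t)$. A ball of radius $N^{-\sigma}$ then contains $\lessapprox N^{1-\sigma-F(\sigma)}$ points. Lemma 4, with exponent $1$, gives sets $P,Q$ of size $\approx N$ in two unit squares, with
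$$\sum_{q\in Q}\Big|\sum_{p\in P}c_pe(\Phi(p-q))\Big|\gtrapprox N^2 .$$
Their time differences lie between $1$ and some $M\lessapprox1$. Write $v(p,q)=(X_p-X_q)/(t_p-t_q)$.

**Step 1: correlation at all widths.** Call the dyadic $\rho$-squares *blocks*. There are $\lessapprox N/(\rho N')$ blocks meeting $P$. For $q\in Q$, a block $I$, and a dyadic interval $\tau$ with $w_0\le|\tau|\le\rho$, consider the inequality

$$\Big|\sum_{p\in P\cap I,\ v(p,q)\in\tau}c_pe(\Phi(p-q))\Big|\ge\epsilon|\tau|N'.\tag{4.1}$$

For each $(q,I)$, the maximal intervals violating it contribute $O(\epsilon\rho N')$. So, for a suitable $\epsilon\gtrapprox1$, there are $\gtrapprox N^2$ pairs $(p,q)$ such that (4.1) holds for the block containing $p$ and every such $\tau\ni v(p,q)$.

**Step 2: removing exceptional directions.** This is a Marstrand–Kaufman argument. Let $\pi_v(X,t)=X-vt$ for $|v|\le2$, and let $W=N^\eta$. Call $(p,v)$ *typical* if, for all dyadic $w,w',N^{-\sigma}\ge w_0$ with $\sigma\ge0$,

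$$\#\{p'\in P:|p'-p|\le2N^{-\sigma},\ |\pi_v(p'-p)|\le w\}\le WwN^{1-F_*(\sigma)},\tag{4.2}$$
$$\#\{p',p''\in P\cap I:|\pi_v(p'-p)|\le w,\ |\pi_v(p'-p'')|\le w'\}\le W^2ww'N'^2.\tag{4.3}$$

Here $I$ is the block containing $p$.

A point at distance $d$ from $p$ is counted in (4.2) for a set of $v$ of measure $O(w/d)$. So the left side has mean $\lessapprox wN^{1-F_*(\sigma)}$ in $v$. Now sum the left side of (4.3) over those $p$ satisfying (4.2). Each pair is counted $\lessapprox WwN'$ times, and the mean number of pairs is $\lessapprox Nw'N'$. Hence the set $\mathcal E$ of atypical $(p,v)$ has measure $\lessapprox N/W$.

Discard $(p,q)$ if $(p,v)\in\mathcal E$ for all $v$ within $w_0/M$ of $v(p,q)$. Let $\phi\ge0$ be a band-limited approximate identity at scale $w_0$, and put
$$Y(z,v)=\frac1N\sum_{q}\phi(z-\pi_vq),\qquad Y_{\mathcal E}(z,v)=\frac1N\sum_{p:(p,v)\in\mathcal E}\phi(z-\pi_vp).$$
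The number of discarded pairs is $\lessapprox N^2\iint Y_{\mathcal E}Y$.

By the projection-slice theorem and the ball bound, the part of $Y$ with $z$-frequency $\sim N^\sigma$ has squared $L^2$ norm $\lessapprox N^{-F(\sigma)}$. The same calculation for $P$ gives $\|Y_{\mathcal E}\|_2\lessapprox1$. Also $\|Y_{\mathcal E}\|_1\lessapprox1/W$, and the part of $Y$ with frequency at most $W^{1/2}$ is $\tilde O(W^{1/2})$. Therefore
$$\iint Y_{\mathcal E}Y\lessapprox N^{-\eta/2}+N^{-F_*(\eta/2)/2}.$$

Do the same with $P$ and $Q$ exchanged, and let $\eta\to0$ slowly. Then $\gtrapprox N^2$ pairs from Step 1 survive. Each satisfies (4.2) and (4.3) at both ends, with $v=v(p,q)$ and $W\lessapprox1$.

**Step 3: choosing a line and sample times.** By pigeonholing, $\gtrapprox n^4$ surviving pairs lie within $n^2/N$ of one line $\ell$, with slopes within $n^2/N$ of its slope. From now on, $x$ denotes $N$ times the signed horizontal distance from $\ell$. Write $p=(x,t)$ and $q=(y,s)$. For $|x|,|y|\le N^{1/4}$, Taylor's theorem gives

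$$\Phi(p-q)=\text{linear}+b\,\frac{(x-y)^2}{t-s}+\text{negligible},\qquad b\sim1.\tag{4.4}$$

Let $P_0,Q_0$ be the endpoints of these pairs. By (4.2), each set has $\lessapprox n^2$ points, of which $\lessapprox n^2N^{-F_*(\sigma)}$ lie in any time interval of length $N^{-\sigma}$, for $\sigma\le\nu$. Also,

$$\text{each }1\times n^{-2}\text{ rectangle contains }\lessapprox n\text{ points of }Q_0.\tag{4.5}$$

Keep the $\gtrapprox n^2$ points of $P_0$ that have $\gtrapprox n^2$ partners, and put $\gamma=F_*(\sigma_1/5)$. Covering their times takes $\gtrapprox N^\gamma$ intervals of length $\rho^{1/5}$, but only $O(N^{\gamma/2})$ intervals of length $N^{-\gamma/2}$.

Fix $\eta_1>0$ with $3\eta_1(3/\gamma)^3\le\nu$. Pigeonholing the intermediate scales gives $\sigma\in[\gamma/2,\sigma_1/5]$ and an interval $J$ of length $\delta=N^{-\sigma}$ with the following property: the number of $\delta N^{-\eta_1}$-separated times in $J$ is at least a fixed positive power of $N$. Note that $\rho\le\delta^5$.

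Let $K=\lceil1/\sigma\rceil\le3/\gamma$. By Hölder's inequality, some $K$ of the corresponding points $p_1,\dots,p_K$ have a set $Q_1$ of $\gtrapprox n^2$ common partners. Denote their times by $t_k$ and their blocks by $I_k$.

Let $n_j=n^3\delta^{-j}$ for $0\le j\le j_*$, where $j_*\le K$ is maximal with $n_{j_*}\le N^{1/4}$. Put $P_{kj}=\{p\in P\cap I_k:|x|\le n_j\}$.

For $q\in Q_1$, apply (4.1) with $\tau\ni v(p_k,q)$ of length $\sim n_j/(10MN)$. Together with (4.2), this gives $|P_{kj}|\approx n_jN'/N$. By (4.3),

$$\text{a proportion }\lessapprox\lambda\text{ of pairs in }P_{kj}\text{ have }|x-x'|\le\lambda n_j\qquad(\rho\le\lambda\le1).\tag{4.6}$$

The sector in (4.1) is an $x$-interval, apart from boundary strips of width $O(\rho n_j)$. By (4.6), a strip of width $\lambda n_j$ contains a proportion $\lessapprox\lambda^{1/2}$ of $P_{kj}$. So we may round the sector to one of $\lessapprox1$ intervals. After passing to a dense subset of $Q_1$, these intervals do not depend on $q$. Thus there are bounded coefficients with
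$$\big|\mathbb E_{p\in P_{kj}}c_p^{kj}e(\Phi(p-q))\big|\gtrapprox1\qquad\text{for all }k,j\text{ and all }q\in Q_1.$$

Let $r=\lfloor1/(50\sigma)\rfloor$. For $\mathbf q\in Q_1^{2r}$, define
$$\psi_{\mathbf q}(x,t)=b\sum_{i=1}^{2r}(-1)^i\frac{(x-y_i)^2}{t-s_i}.$$
Take independent uniform points $p_{kj}\in P_{kj}$. For suitable unimodular $d_q$, the quantity $|\mathbb E_qd_qe(\sum_{k,j}\Phi(p_{kj}-q))|$ has mean $\gtrapprox1$. Expand its $2r$-th moment and use (4.4). We find that

$$\big|\mathbb E_{P_{kj}}e(\psi_{\mathbf q})\big|\gtrapprox1\quad\text{for all }k,j\tag{4.7}$$

for $\gtrapprox n^{4r}$ tuples $\mathbf q$. Discard the negligible proportion in which two of the $s_i$ are within $\delta$.

Let $Z_j$ be the least number of sets of diameter $1$ in $L^\infty([-n_j,n_j]\times J)$ that cover the remaining functions $\psi_{\mathbf q}$.

**Step 4: upper bound.** The coefficient of $(x/n_0)^i((t-t_1)/\delta)^l$ in $\psi_{\mathbf q}$ is $O(n^6\delta^l)$, and $i\le2$. Only $l\le7\nu/\sigma$ matters. Hence $Z_0\lesssim n^{144\nu/\sigma}$.

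Fix $\psi_0$ in one of the covering sets at level $j$, and let $\psi$ be another member. With $z=x/n_{j+1}$, write
$$\psi-\psi_0=A(t)z^2+B(t)z+C(t).$$
Up to negligible errors on $2J$, the functions $A,B,C$ are polynomials of degree less than $K$, with $|A|,|B|\lesssim\delta^{-2}$ and $|C|\lesssim1$. On $I_k$ they differ from their values at $t_k$ by $O(\rho\delta^{-3})$, which is negligible.

Apply Lemma 5 on $P_{k,j+1}$ with coefficients $e(\psi_0)$, using (4.6) and (4.7). It confines $(A(t_k),B(t_k))$ to $\lessapprox1$ unit squares. By Lagrange interpolation, values at $t_1,\dots,t_K$ known to within $O(1)$ determine the three polynomials to within $O(N^{\eta_1K})$. They range over a space of dimension $3K$, so $Z_{j+1}\lessapprox N^{3\eta_1K^2}Z_j$. Therefore

$$Z_{j_*}\lessapprox nZ_0\lesssim n^{0.0145/\sigma}.\tag{4.8}$$

**Step 5: lower bound.** Suppose $\psi_{\mathbf q}$ and $\psi_{\mathbf q'}$ lie in one covering set at level $j_*$. Put
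$$\alpha(t)=\sum_i\frac{(-1)^i}{t-s_i},\qquad\beta(t)=\sum_i\frac{(-1)^iy_i}{t-s_i},$$
and define $\alpha',\beta'$ likewise from $\mathbf q'$. Since $n_{j_*}\ge N^{0.24}$, we have $|\alpha-\alpha'|\lesssim N^{-0.48}$ and $|\beta-\beta'|\lesssim N^{-0.24}$ on $J$.

The function $(\alpha-\alpha')\prod_k(t-s_k)(t-s_k')$ is a polynomial of degree less than $4r$. Extrapolating it from $J$ to $t=s_i$ gives
$$\prod_{k\ne i}|s_i-s_k|\prod_k|s_i-s_k'|\lessapprox\delta^{-4r}N^{-0.48}.$$
All but at most one of the factors are at least $\delta/2$, and $\delta^{-8r}\le N^{0.16}$. So there is a permutation $\pi$ with $|s_i-s'_{\pi(i)}|\lessapprox N^{-0.32}$.

Replace $s'_{\pi(i)}$ by $s_i$ in $\beta'$, with error $\tilde O(n^2N^{-0.32})$. The same extrapolation gives $|y_i\pm y'_{\pi(i)}|\lessapprox\delta^{-4r}N^{-0.24}$ for the appropriate sign, which is negligible.

By (4.5), each covering set therefore contains $\lessapprox n^{2r}$ tuples. Hence $Z_{j_*}\gtrapprox n^{2r}\ge n^{0.03/\sigma}$, contradicting (4.8). ∎

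## 5. Proof of Proposition B

It suffices to prove
$$m(\nu,4\sigma/3)=m(\nu,\sigma)\qquad(0<\sigma\le1.2\nu_0),$$
since we can iterate this and use continuity at $\sigma=0$.

Put $n=N^\nu$, $\delta=N^{-\sigma}$, $b=\delta^{-2/3}$ and $\gamma=N^{-2\nu_0}$. Call the dyadic $b\times\gamma$ rectangles *bricks*. By hypothesis, each occupied brick contains $\approx b$ points.

Take a linked triple. Restrict its set $P$ to one $n\times\delta$ rectangle, so that $|P|\approx N^{m(\nu,\sigma)}$. Split the sums in (3.2) into bricks and pigeonhole. This gives a brick $Q_j$ in each of the other two cells such that Lemma 6 applies, with $P$ grouped by bricks. Fix a time $s_j$ in $Q_j$.

Let $p_1,p_2$ share a brick, and let $q=(y,s)\in Q_j$. Differentiating $(x-y)^2/(t-s)$ in $s$ and $y$ shows that
$$\Phi(p_1-q)-\Phi(p_2-q)=\text{const}-2\,\frac{x_1-x_2}{t_1-s_j}\,y+O(nb\gamma+n^2\gamma^2)+\text{negligible},$$
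where the constant is independent of $q$. The whole error is negligible, since $nb\le N^{1.9\nu_0}$.

For a quadruple from Lemma 6, put $h=x_1-x_2$ and $h'=x_3-x_4$, so that $|h-h'|\le2$. Its phase on $Q_j$ is linear in $y$, with frequency $-2\lambda_j$, where
$$\lambda_j=\frac h{t_1-s_j}-\frac{h'}{t_3-s_j}=O(1).$$
By Lemma 5 and pigeonholing, $\gtrapprox b|P|^2$ quadruples satisfy $\lambda_j=c_j+O(1/b)$ for $j=1,2$, with fixed $c_j=O(1)$. By (B1), we may also assume $|h|\gtrapprox b$.

Multiply by $t_3-s_j$ and use $|t_3-t_1|\le\delta\le1/b$:
$$h-h'+\frac{h(t_3-t_1)}{t_1-s_j}=c_j(t_1-s_j)+\tilde O(1/b).$$
Subtract the two equations. Since $|s_1-s_2|\ge1$, the pair $(p_1,p_2)$ determines $t_3$ to within $\tilde O(b^{-2})=\tilde O(\delta^{4/3})$.

Given $p_1,p_2,p_3$, there are $\lessapprox1$ choices of $p_4$. Therefore
$$b|P|^2\lessapprox b|P|N^{m(\nu,4\sigma/3)},$$
as required. ∎

## 6. Approximate derivations

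Write $\Delta_hf(x)=f(x+h)-f(x)$.

**Lemma 7.** *Let $f,L,G$ be step functions, with $f$ defined on $A\subset[0,1]$. Suppose a set of triples $(x,h,k)$ of measure $\gtrapprox1$ satisfies $x,x+h,x+k,x+h+k\in A$ and*
$$\Delta_h\Delta_kf(x)=L(hk)+\tilde O(1),\qquad\Delta_h\Delta_k(xf)(x)=G(hk)+\tilde O(1).$$
*Then $f$ is within $\tilde O(1)$ of an affine function on a subset of $A$ of measure $\gtrapprox1$.*

We use standard sumset estimates for Lebesgue measure on $\mathbb R^2$ (see [T]). Below, the sets are bounded and have measure $\approx1$.

* *Balog–Szemerédi–Gowers.* If $\|1_X*1_X\|_2\gtrapprox1$, then $X$ has a dense subset $Y$ with $|Y-Y|\lessapprox1$.
* *Ruzsa calculus.* The relation $|X-Y|\lessapprox1$ is transitive. It implies that any sum or difference of boundedly many copies of $X$ is covered by $\lessapprox1$ translates of $Y-Y$.

Step 3 follows the ring arguments of Katz and Tao [KT]. Its midpoint trick is related to one of Guth, Katz and Zahl [GKZ].

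*Proof.* Write $\equiv$ for equality up to $\tilde O(1)$. We may assume that $h,k$ have fixed signs and $|h|,|k|\gtrapprox1$. All changes of variables below then have Jacobian $\approx1$. We use the identity

$$k\Delta_hf(x)+h\Delta_kf(x)=\Delta_h\Delta_k(xf)(x)-(x+h+k)\Delta_h\Delta_kf(x).\tag{6.1}$$

**Step 1: $L$ is affine.** Keep only values of $u=hk$ whose fibre of triples has measure $\gtrapprox1$. Fix a popular $x$ and divide (6.1) by $hk$. For suitable functions $f_*,G_*$, a dense set of $(h,k)$ satisfies
$$f_*(h)+f_*(k)+(1/h+1/k)L(hk)\equiv G_*(hk).$$

By Cauchy–Schwarz, this holds at all four points $(h,k),(ah,k),(h,bk),(ah,bk)$ for a dense set of $(u,a,b,h)$, where $k=u/h$. The alternating sum eliminates $f_*$. It shows that $B_1/(ah)+hB_2/(bu)$ is independent of $h$ up to $\tilde O(1)$, where
$$B_1=a(L(u)-L(bu))-L(au)+L(abu),$$
$$B_2=b(L(u)-L(au))-L(bu)+L(abu).$$

Three well-separated values of $h$ give $B_1\equiv B_2\equiv0$. Subtracting,
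$$(a-b)L(u)+(b-1)L(au)+(1-a)L(bu)\equiv0 .$$
Fix popular $u,b$ with $|b-1|\gtrapprox1$, and vary $a$. It follows that $L$ agrees with an affine function, up to $\tilde O(1)$, on a dense set of the retained values. So $L(hk)\equiv2c\,hk+c'$ on a dense set of triples.

**Step 2: removing $L$.** Put $f_1=f-cx^2$. Then $\Delta_hf_1(x)\equiv\Delta_hf_1(x+k)-c'$.

For each popular $h$, consider the bipartite graph of pairs $(x,x+k)$. Discard the $x$ of small degree. Then keep only the $x$ adjacent to one popular vertex on the other side, together with all their edges. Repeat with $h$ and $k$ exchanged. We obtain bounded functions $g_1,g_2$ and a dense set of triples on which
$$\Delta_hf_1(x)\equiv g_1(h),\qquad\Delta_kf_1(x)\equiv g_2(k).$$

Identity (6.1) for $f_1$ now reads
$$kg_1(h)+hg_2(k)\equiv G(hk)-3c\,hk(2x+h+k)-c'(x+h+k).$$
Varying $x$ gives $6c\,hk+c'\equiv0$ for a dense set of $(h,k)$. Hence $c\equiv c'\equiv0$. So, on a dense set of pairs,

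$$kg_1(h)+hg_2(k)\equiv G(hk).\tag{6.2}$$

For each $h$ and $k$ that occurs, we may assume that $\Delta_hf\equiv g_1(h)$ and $\Delta_kf\equiv g_2(k)$ on sets of measure $\gtrapprox1$.

**Step 3: a ring argument.** Identify $\mathbb R^2$ with the ring $\mathbb R[\iota]/(\iota^2)$, and put $z_h=h+\iota g_1(h)$. Let $\Gamma_0$ be the graph of $g_2$ over the $k$ that are popular in (6.2), thickened vertically by $1$.

Each point of $\Gamma_0$ is a popular difference of the $\tilde O(1)$-thickened graph of $f$. By Cauchy–Schwarz, $\|1_{\Gamma_0}*1_{\Gamma_0}\|_2\gtrapprox1$. Choose a dense $\Gamma_1\subset\Gamma_0$ such that $\Gamma=\Gamma_1-\Gamma_1$ has measure $\lessapprox1$.

By (6.2), for a dense set of $h$, multiplication by $z_h$ sends a dense part of $\Gamma_1$ into the thickened graph of $G$. That graph has measure $\lessapprox1$. So there are $h_0$ and a dense set $H$ with $|z_h\Gamma_1\cap z_{h_0}\Gamma_1|\gtrapprox1$ for all $h\in H$.

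Call $z=a+\iota a'$ *tame* if $|a|\lessapprox1$ and $z\Gamma$ is covered by $\lessapprox1$ translates of $\Gamma$. Ruzsa calculus gives the following, uniformly for any bounded number of operations.

* Each $z_h/z_{h'}$ with $h,h'\in H$ is tame.
* Sums, differences and products of tame elements are tame.
* The inverse of a tame element with $|a|\gtrapprox1$ is tame.

Moreover, *if $\iota a'$ is tame, then $a'\equiv0$*. Indeed, $\iota a'\Gamma$ is a vertical set of linear measure $\gtrapprox|a'|$. The vertical fibres of $\Gamma$ have measure $\lessapprox1$, because $|\Gamma+\Gamma|\lessapprox1$ and $\Gamma$ projects onto a set of measure $\gtrapprox1$.

For every $a\in[0,1]$, Fubini's theorem gives $h_1,\dots,h_4\in H$ with $h_1-ah_3=h_2-ah_4$ and $|h_3-h_4|\gtrapprox1$. Thus
$$a+\iota d(a):=\frac{z_{h_1}-z_{h_2}}{z_{h_3}-z_{h_4}}$$
is tame. We may reset $d(0)=d(1)=0$. The function $d$ is bounded for each $R$, and
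$$d(a)+d(b)-2d\Big(\frac{a+b}2\Big)\equiv0\qquad\text{for all }a,b\in[0,1].$$
Every point of $[0,1]$ is the midpoint of an endpoint and another point of $[0,1]$. So $\sup|d|\le\frac12\sup|d|+\tilde O(1)$, and $d\equiv0$.

Finally, for $h,h'\in H$ with $|h|\le|h'|$, the element
$$\frac{z_h}{z_{h'}}=\frac h{h'}\Big(1+\iota\Big(\frac{g_1(h)}h-\frac{g_1(h')}{h'}\Big)\Big)$$
is tame. Comparing it with $h/h'+\iota d(h/h')$ shows that $g_1(h)\equiv\beta h$ on $H$, for a constant $\beta$. For some $x$, we then have $f(x+h)\equiv f(x)+\beta h$ for a dense set of $h$. ∎

## 7. Proof of Proposition C

We may assume $\nu<\sigma<2\nu$. Put $n=N^\nu$ and $\delta=N^{-\sigma}$, so that $n\delta$ is negligible. Pass to a dense subset of $V$ such that the points of each cell lie in one $n\times\delta$ rectangle and have distinct values of $\lfloor x\rfloor$.

Consider a linked triple, and translate its column to $0\le x<n$. Write its points as $p=(x,T_0+t)$ and $q=(y,T_j+s)$, with $|t|,|s|\lessapprox\delta$. Put $D_j=T_0-T_j$. By (3.1), up to a negligible error,
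$$\Phi(p-q)=\frac{(x-y)^2}{D_j}-\frac{(x-y)^2(t-s)}{D_j^2}.$$

Lemma 6, with one group, gives $\gtrapprox n^3$ quadruples whose values of $\lfloor x\rfloor$ have the form $a,a+h,a+k,a+h+k$. For these, $\Delta x=O(1)$ and $\Delta(x^2)=2hk+O(n)$. Hence, up to a constant and a negligible error,

$$\Delta\Phi(\cdot-q)=D_j^{-2}\Big[\,2\big(\Delta(xt)-D_j\Delta x\big)y-(\Delta t)y^2+2hk\,s\Big].\tag{7.1}$$

In the variable $y/n$, the linear and quadratic coefficients are $O(n)$. So Lemma 5 applies with $B\sim n$.

**Step 1: the points lie on lines.** Up to a negligible error, the last term of (7.1) depends on the quadruple only through $\lfloor hk/n\rfloor$. For each value of this integer, absorb that term into the coefficients in Lemma 5.

After pigeonholing, $\lfloor hk/n\rfloor$ determines $\Delta t$ to within $\tilde O(n^{-2})$. It also determines $\Delta(xt)-D_j\Delta x$ to within $\tilde O(n^{-1})$, for both $j$. Since $|D_1-D_2|\gtrsim1$, it determines $\Delta(xt)$ to within $\tilde O(n^{-1})$.

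For each point of $P$, set $f=n^2t$ on $[\lfloor x\rfloor/n,(\lfloor x\rfloor+1)/n)$. Replace each integer triple by the cube $n^{-1}((a,h,k)+[0,\frac13)^3)$. Since $|f|\le n$, this changes $xf$ by $O(1)$. The product of the last two coordinates determines $\lfloor hk/n\rfloor$ up to $O(1)$ choices. After one more pigeonholing, Lemma 7 applies. So $\gtrapprox n$ points of $P$ lie within vertical distance $\tilde O(n^{-2})$ of a line, and by pigeonholing we may reduce this distance to $n^{-2}$.

This argument applies to every dense subset of $V$, by Lemma 4. It follows that, for each fixed $\eta>0$ and all large $N$, at least half of $V$ lies in cells having $nN^{-\eta}$ points within $n^{-2}$ of a line. Otherwise we could apply the argument to the remaining cells.

Let $\eta\to0$ slowly. We obtain a dense subset of $V$ in which the points of each cell $C$ have times

$$T_C+\beta_Cx+O(n^{-2}),\qquad|\beta_C|\lessapprox\delta/n,\tag{7.2}$$

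where $x$ is measured from the left edge of the column.

**Step 2: a line is horizontal.** Take a linked triple in this subset, and use the $T_C$ as reference times. Write $u=2hk$ and $s=\beta_jy+e_q$, with $|e_q|\lesssim n^{-2}$. We have $\Delta(xt)=\beta_0u+O(1/n)$.

Divide the range of $u$ into $\lessapprox1$ intervals, short enough that $e(ue_q/D_j^2)$ may be frozen on each. Apply Lemma 5 to (7.1) with these frozen coefficients, and pigeonhole. For $\gtrapprox n^3$ quadruples,
$$\frac{2\beta_0+\beta_j}{D_j}\,u-2\Delta x=c_j+\tilde O(1/n)\qquad(j=1,2),$$
with fixed $c_j$. Subtract the two equations. The values of $u$ have diameter $\gtrapprox n^2$, so

$$\frac{\beta_1+2\beta_0}{T_1-T_0}=\frac{\beta_2+2\beta_0}{T_2-T_0}+\tilde O(n^{-3}).\tag{7.3}$$

Thus $(T_0,-2\beta_0)$, $(T_1,\beta_1)$ and $(T_2,\beta_2)$ are collinear up to $\tilde O(n^{-3})$.

Now use all five cells of Lemma 4. The triples $(C;C',C_l)$ give one affine function $\ell$ with $\beta_{C_l}=\ell(T_{C_l})+\tilde O(n^{-3})$ for $l=0,1,2$. The triple $(C_0;C_1,C_2)$ gives $-2\beta_{C_0}=\ell(T_{C_0})+\tilde O(n^{-3})$. Hence $\beta_{C_0}=\tilde O(n^{-3})$.

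By (7.2), $C_0$ has $\gtrapprox n$ points in a time interval of length $\tilde O(n^{-2})$. So $(\nu,2\nu)$ is flat. ∎

This completes the proof of Theorem 3.

## 8. Proof of Theorem 1

Return to the coordinates of §2. In the coordinates adapted to a point $\xi$, horizontal lines annihilate the axis of the osculating parabola. Removing the cubic Taylor coefficient shows that, in the original coordinates, they have slope
$$\beta(\xi)=-\frac{\varphi'''}{3(\varphi'')^2-\varphi'\varphi'''}(\xi).$$
This function is bounded in $C^7$.

The direction is affinely invariant, so the same formula applies in the coordinates adapted to $\xi_\theta$. There, the third derivative of the graphing function is therefore $O(|\beta(\xi)-\beta(\xi_\theta)|)$. Suppose $|\beta'|\lessapprox N^{-b}$ within distance $N^{-1/5}$ of $\xi_\theta$. Then $|\varphi_N(\xi)-\xi^2/4|\lessapprox N^{-2-b}|\xi|^4$ for $|\xi|\le N^{3/4}$, and so

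$$\text{every }\nu<\min\big(\tfrac12+\tfrac b4,\ \tfrac34\big)\text{ is admissible}.\tag{8.1}$$

**Claim.** *If $\nu\in(1/3,3/4)$ is admissible for $\gtrapprox N$ of the intervals in Proposition 2(b), then (8.1) holds for $\gtrapprox N$ of them with $b=\frac67(3\nu-1)$.*

Apply Theorem 3 to each $U_\theta$. Its losses are uniform in $\theta$, since otherwise we could apply it along a sequence of worst choices. A dense set of points of $U$ therefore lies in *$\theta$-planks*: parallelograms of length $O(N^{1+\nu})$, thickness $O(N^{2-2\nu})$ and slope $\beta(\xi_\theta)$, each containing $\gtrapprox N^\nu$ points of $U$.

Some $p\in U$ lies in a $\theta$-plank for $\gtrapprox N$ values of $\theta$. By Proposition 2(a), these planks together contain $\lessapprox N^\nu$ points, and most points of each are at distance $\gtrapprox N^{1+\nu}$ from $p$. So one such distant point lies in $\gtrapprox N$ of the planks. For these $\theta$,
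$$\beta(\xi_\theta)=\beta_0+\tilde O(\varepsilon),\qquad\varepsilon=N^{1-3\nu},$$
with $\beta_0$ fixed.

Divide $[0,1]$ into intervals of length $\lambda=\varepsilon^{1/7}\ge N^{-1/5}$. Keep those containing $\gtrapprox\lambda N$ of these points $\xi_\theta$. Each contains seven such points separated by $\gtrapprox\lambda$. At those points, the Taylor polynomial of $\beta-\beta_0$ of degree six is $\tilde O(\varepsilon)$. Lagrange interpolation gives $|\beta'|\lessapprox\varepsilon/\lambda=\varepsilon^{6/7}$ on the tripled interval. This proves the claim.

We start with $b=0$, so $\nu=0.49$ is admissible. The claim gives $b>0.402$, so $\nu=0.6$ is admissible. A second application gives $b>0.685$, so $\nu=0.67$ is admissible.

Theorem 3 now produces a plank of thickness $O(N^{0.66})$ containing $\gtrapprox N^{0.67}$ points of $U$. Some strip of width $1$ therefore contains $\gtrapprox N^{0.01}$ points of $U$. This contradicts (2.1) and proves Theorem 1. ∎
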